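\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{The Poisson law for exponentially mixing diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the visits of an exponentially mixing diffeomorphism to small balls obey the Poisson law at almost every centre. Only correlations of order two are assumed to decay. The invariant measure may be any smooth or SRB measure, and zero Lyapunov exponents are allowed. This removes the hypothesis of exponential mixing of all orders from a theorem of Dolgopyat--Fayad--Liu. The main step is the asymptotic independence of long orbit segments.
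\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^{1+\alpha}$ diffeomorphism, $0<\alpha\le1$, of a closed Riemannian manifold $M$ of dimension $d\ge1$, and let $\mu$ be an invariant probability measure. The system is \emph{exponentially mixing} if there are $C_0,\eta>0$ such that
\begin{equation}\label{EM}\tag{EM}
\big|\mu(\phi\cdot\psi\circ f^n)-\mu(\phi)\mu(\psi)\big|\le C_0\,e^{-\eta n}\,\|\phi\|_{\Lip}\|\psi\|_{\Lip}
\end{equation}
for all $n\ge0$ and all Lipschitz functions $\phi,\psi$. Using H\"older or $C^k$ norms leads to the same notion. The visits of the orbit of $y$ to a ball $B=B(x,r)$ are recorded by the point measure
$$
N_B(y):=\sum_{k\ge1}1_B(f^ky)\,\delta_{k\mu(B)} .
$$
We say that the \emph{Poisson law holds at $x$} if, for $y$ distributed according to $\mu$, the process $N_{B(x,r)}$ converges in distribution as $r\to0$ to the Poisson process of intensity one on $[0,\infty)$. In particular, the normalized first hitting time is then asymptotically exponential. This paper concerns the question of whether \eqref{EM} alone forces the Poisson law.

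The first results of this type, due to Pitskel \cite{Pit} and Hirata \cite{Hir}, deal with Markov chains and Axiom A systems. Dolgopyat \cite{Dol} treated partially hyperbolic systems whose unstable leaves equidistribute rapidly. Non-uniformly hyperbolic systems were studied by Chazottes--Collet \cite{CC}, P\`ene--Saussol \cite{PS} and Su--Bunimovich \cite{SB}, and certain systems with product structure by Auer \cite{Au}. All these works use a geometric or symbolic structure that comes with quantitative bounds.

Without such a structure, \eqref{EM} is known to determine return and hitting times on the logarithmic scale, by the work of Saussol \cite{Sau} and Galatolo \cite{Gal}. Dolgopyat, Fayad and Liu \cite{DFL} obtained the Poisson law for smooth measures under the assumption of exponential mixing \emph{of all orders}. This requires, for every $j\ge2$, a bound of the form
\begin{equation}\label{eq:multi}
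\Big|\mu\Big(\prod_{i=1}^j\phi_i\circ f^{n_i}\Big)-\prod_{i=1}^j\mu(\phi_i)\Big|\le C_j\,e^{-\eta_j\min_{i\ne i'}|n_i-n_{i'}|}\prod_{i=1}^j\|\phi_i\|_{\Lip}.
\end{equation}
The hypothesis is natural, since the $j$-th moment of $N_B$ is a sum of $j$-correlations, and Poisson laws in homogeneous dynamics are derived from estimates of the same kind \cite{BGP,GO}. However, we know of no proof that \eqref{EM} implies \eqref{eq:multi} for a general diffeomorphism, even when $j=3$. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} showed that a smooth measure satisfying \eqref{EM} is Bernoulli, but this measure-theoretic property does not by itself control visits to balls. To our knowledge, the Poisson law under \eqref{EM} alone has remained open.

Our first result shows that no higher-order hypothesis is needed.

\begin{theorem}\label{th:smooth}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of $M$ which is exponentially mixing with respect to a smooth invariant probability measure $\mu$. Then the Poisson law holds at $\mu$-almost every point.
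\end{theorem}

The argument also covers dissipative systems. Recall that $\mu$ is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and its conditional measures on unstable manifolds are absolutely continuous. Zero exponents are not excluded. The measure in Theorem \ref{th:smooth} has positive entropy by \cite{DKRH}, so it is SRB by Ruelle's inequality and Pesin's absolute continuity theorem \cite{BP}. Hence Theorem \ref{th:smooth} is a special case of the following one.

\begin{theorem}\label{th:srb}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of $M$, and let $\mu$ be an SRB measure satisfying \eqref{EM}. Then the Poisson law holds at $\mu$-almost every point.
\end{theorem}

No tower, dominated splitting or bound on the size of Pesin sets is assumed, and there is no hypothesis on the measure of thin annuli.

The method also applies to the Birkhoff sums $S_n=\sum_{k<n}\phi\circ f^k$ of a real Lipschitz function with $\mu(\phi)=0$. We set $\sigma^2:=\sum_{k\in\mathbb Z}\mu(\phi\cdot\phi\circ f^k)$.

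\begin{theorem}\label{th:clt}
Under the assumptions of Theorem \ref{th:srb}, every limit point of the laws of $S_n/\sqrt n$ is infinitely divisible. These laws converge to $\mathcal N(0,\sigma^2)$ if and only if the sequence $S_n^2/n$ is uniformly integrable.
\end{theorem}

Thus the bound $\mu(S_n^4)=O(n^2)$ suffices for the central limit theorem. We do not know whether \eqref{EM} implies uniform integrability, so we do not settle the central limit theorem in general. Nor do we prove \eqref{eq:multi}.

All three theorems come from a decorrelation result for long orbit segments (Theorem \ref{ThmA}). We prove it by the mechanism that Bj\"orklund and Gorodnik \cite{BG} used to pass from single to multiple equidistribution (see also \cite{BEG}). One moves the base point in an expanding direction along which the measure is invariant, by an amount that the slow factors do not notice. One then inducts on the number of factors, and concludes with the Cauchy--Schwarz inequality and an estimate for pairs. In \cite{BG} the motion is along a unipotent subgroup. Here it is along an unstable disc, and the invariance is only approximate.

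Comparing an unstable disc with its thickening is an idea of Margulis \cite{Mar}. Its use at exponentially small scales in the presence of zero exponents is due to \cite{DKRH}, and for smooth measures Theorem \ref{ThmA} is close in spirit to the matching of unstable pieces in that paper. That matching relies on a fake centre-stable foliation for the whole time interval. Our induction needs only a linear approximation of the dynamics at each step.

\section{General result}

From now on, $f$ and $\mu$ are as in Theorem \ref{th:srb}. Products of copies of $M$ carry the maximum metric. For a finite interval $I$ of integers and a function $G:M^I\to\bC$, we write
$$
G[x]:=G\big((f^kx)_{k\in I}\big).
$$

\begin{theorem}\label{ThmA}
For every $\delta\in(0,1)$ there are $\kappa>0$ and a sequence $\eps_n\to0$ with the following property. Let $I_1,\dots,I_\ell\subset\{0,\dots,n\}$ be intervals of integers at mutual distance at least $\delta n$. Let $G_i:M^{I_i}\to\bC$ satisfy $|G_i|\le1$ and $\Lip(G_i)\le e^{\kappa n}$. Then
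$$
\Big|\int_M\prod_{i=1}^\ell G_i[x]\,d\mu(x)-\prod_{i=1}^\ell\int_MG_i[x]\,d\mu(x)\Big|\le\eps_n .
$$
\end{theorem}

Grouping factors and applying \eqref{EM} gives such an estimate when the gaps exceed a large multiple of the lengths of the intervals. The content of Theorem \ref{ThmA} is that the gaps may be an arbitrarily small fraction of these lengths. We get no rate for $\eps_n$, because we use the Oseledets theorem.

\section{Notations}

\subsection{Unstable discs}\label{sec:pesin}

The measure $\mu$ is ergodic by \eqref{EM}. For almost every $x$, the Oseledets theorem gives a splitting $T_xM=E^u(x)\oplus E^{cs}(x)$, where $E^u$ corresponds to the positive exponents and
\begin{equation}\label{eq:cs}
\limsup_{n\to\infty}\frac1n\log\big\|Df^n|_{E^{cs}(x)}\big\|\le0 .
\end{equation}
Put $u:=\dim E^u\ge1$. We use the following standard consequence of the unstable manifold theorem on Pesin blocks and the definition of an SRB measure (see \cite{BP,Y}).

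There is $\beta\in(0,1]$ such that, up to a null set, $M$ is a countable disjoint union of Borel sets $\Lambda$ of the following kind. The set $\Lambda$ lies in a chart. There are a bounded open cube $V\subset\bR^u$, a finite measure space $(\Omega,P)$, a constant $C_\Lambda$, and a measurable family of pairwise disjoint graphs $\gamma_\omega(t)=(t,g_\omega(t))$, $t\in V$, $\omega\in\Omega$, contained in unstable manifolds, such that
\begin{align}
&\|\gamma_\omega\|_{C^{1+\beta}}\le C_\Lambda,\tag{U1}\label{U1}\\
&\dist\big(f^{-k}\gamma_\omega(s),f^{-k}\gamma_\omega(t)\big)\le C_\Lambda|s-t|\quad\text{for all }k\ge0,\tag{U2}\label{U2}\\
&\mu|_\Lambda=\int_\Omega(\gamma_\omega)_*\big(p_\omega(t)\,dt\big)\,dP(\omega)\quad\text{with }0\le p_\omega\le C_\Lambda.\tag{U3}\label{U3}
\end{align}
At $\mu$-almost every point $x$ of $\Lambda$, the graph through $x$ is tangent to $E^u(x)$. (The upper bound in \eqref{U3} is arranged by splitting along level sets of the density.)

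We also use the differentiation theorem for finite Borel measures on Riemannian manifolds \cite[2.8.9, 2.9.11]{Fed}. For any Borel set $Y$ and $\mu$-almost every $x\in Y$, we have $\mu(B(x,r)\setminus Y)=o(\mu(B(x,r)))$ as $r\to0$. Such an $x$ is called a density point of $Y$.

\subsection{Smoothing}

Fix a finite atlas and a smooth partition of unity $(\chi_i)$, with $\chi_i$ compactly supported in the $i$-th chart. For a bounded measurable $\psi$ and small $s>0$, put
\begin{equation}\label{eq:A}
A_s\psi(x):=\sum_i\chi_i(x)\avg_{|v|\le s}\psi(x+v).
\end{equation}
Here the sum $x+v$ is formed in the $i$-th chart, and $\avg$ denotes the normalized Lebesgue integral. Then $\|A_s\psi\|_\infty\le\|\psi\|_\infty$ and $\Lip(A_s\psi)\ll s^{-1}\|\psi\|_\infty$.

We regard $M$ as a submanifold of a Euclidean space. By the chain rule, there is $L\ge\max(2,\Lip(f))$ such that
\begin{equation}\label{eq:lin}
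\|Df^w(z)-Df^w(z')\|\le L^w|z-z'|^\alpha\quad\text{for all }w\ge1,
\end{equation}
for $z,z'$ in a fixed neighbourhood of the support of $\chi_i$, in the $i$-th chart. We set
$$
a_*:=1+\alpha^{-1}\log L .
$$

\subsection{Test functions}

In Steps I--III below, $w$ is an integer tending to infinity and all other parameters are fixed. For $x\in M$ we write $x_k:=f^{kw}x$. We denote by $\cL(a)$ the class of functions $G$ on a given power of $M$ with
$$
|G|\le1\quad\text{and}\quad\Lip(G)\le e^{aw}.
$$

\section{Proof of the main theorems}

\subsection{Step I: perturbing the last point}

The following lemma says that a small perturbation applied after the past has been observed cannot be detected one step later. Its proof is given in Section \ref{sec:step}.

\begin{lemma}\label{lem:step}
Fix $a\ge a_*$, $\eps>0$, an integer $j\ge0$ and a chart $i$. Let $\Phi_w:M^{j+1}\times M\to\bC$ and $v_w\in\bR^d$ be sequences with
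$$
|\Phi_w|\le1,\qquad\Lip(\Phi_w)\le2e^{aw},\qquad|v_w|\le e^{-(a+2\eps)w}.
$$
Then, writing $\underline x:=(x_{-j},\dots,x_0)$,
$$
\int_M\chi_i(x)\Big(\Phi_w\big(\underline x,f^wx\big)-\Phi_w\big(\underline x,f^w(x+v_w)\big)\Big)\,d\mu(x)\longrightarrow0 .
$$
\end{lemma}

Since the sequences are arbitrary, the convergence is uniform in $\Phi_w$ and $v_w$.

\subsection{Step II: removing the future (inductive step)}

We now replace a function of finitely many future positions by a function of the present position. The essential point is that the loss in the Lipschitz exponent is arbitrarily small, however many positions there are.

\begin{proposition}\label{prop:elim}
Fix $a\ge a_*$, $\eps>0$ and integers $J,K\ge0$. For all large $w$ and every $G\in\cL(a)$ on $M^{K+1}$, there is $g\in\cL(a+\eps)$ on $M$ such that
$$
\int_MF(x_{-J},\dots,x_0)\big(G(x_0,\dots,x_K)-g(x_0)\big)\,d\mu(x)=o(1)
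$$
for all $F\in\cL(a)$ on $M^{J+1}$. The error is uniform in $F$ and $G$.
\end{proposition}

\begin{proof}
We argue by induction on $K$, for all $a$ and $\eps$ at once. The case $K=0$ is trivial. Let $K\ge1$. Put $\eps':=\eps/6$ and $s:=e^{-(a+2\eps')w}$, and define
$$
G'(y_0,\dots,y_{K-1}):=A_s\big(G(y_0,\dots,y_{K-1},f^w(\cdot))\big)(y_{K-1}).
$$
Then $|G'|\le1$ and $\Lip(G')\le e^{aw}+O(s^{-1})$. Hence $G'\in\cL(a+\eps/2)$ for large $w$.

We claim that
$$
\int_MF(x_{-J},\dots,x_0)\big(G(x_0,\dots,x_K)-G'(x_0,\dots,x_{K-1})\big)\,d\mu(x)=o(1).
$$
Indeed, by invariance of $\mu$ we may take $x_{K-1}$ as the variable of integration. By \eqref{eq:A}, the integral is then a sum over $i$ of averages over $|v|\le s$ of the integrals in Lemma \ref{lem:step}, with $\Phi_w=FG$, $j=J+K-1$, and $\eps'$ in place of $\eps$. This proves the claim.

It remains to apply the inductive hypothesis to $G'$, with parameters $a+\eps/2$ and $\eps/2$.
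\end{proof}

\subsection{Step III: averaging over scales}

Fix an integer $m$ with $\eta m>2a_*+3$. Note that $m$ does not depend on the number $K$ below.

\begin{proposition}\label{prop:two}
Fix $K\ge0$. Uniformly in $F,G\in\cL(a_*)$ on $M^{K+1}$,
$$
\int_MF(x_{-K},\dots,x_0)\,G(x_m,\dots,x_{m+K})\,d\mu
=\int_MF(x_{-K},\dots,x_0)\,d\mu\int_MG(x_0,\dots,x_K)\,d\mu+o(1).
$$
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:elim} with base point $x_m$, $J=K+m$ and $\eps=1$. Up to an error $o(1)$, it replaces $G(x_m,\dots,x_{m+K})$ by $g(x_m)$ for some $g\in\cL(a_*+1)$. Testing against the constant function shows that the mean of $G$ is $\mu(g)+o(1)$. Put $h:=(g-\mu(g))/2\in\cL(a_*+1)$. It suffices to prove that
$$
\mathcal I:=\int_MF(x_{-K},\dots,x_0)\,h(x_m)\,d\mu=o(1).
$$

Fix an integer $R\ge1$, and let $a_j:=a_*+1+j/R$. For $j=1,\dots,R$, apply Proposition \ref{prop:elim} to the function $(y_0,\dots,y_m)\mapsto h(y_m)$, with $a=a_{j-1}$, $\eps=1/R$ and $J=K$. This gives $g_j\in\cL(a_j)$ such that
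\begin{equation}\label{eq:gj}
\int_MF'(x_{-K},\dots,x_0)\big(h(x_m)-g_j(x_0)\big)\,d\mu=o(1)\quad\text{for all }F'\in\cL(a_{j-1}).
\end{equation}
If $i<j$, we may take $F'=\overline{g_i}(x_0)$ in \eqref{eq:gj}. Since $\mu(h)=0$, it follows from \eqref{EM} and the choice of $m$ that
$$
\mu(\overline{g_i}\,g_j)=\mu\big(\overline{g_i}\cdot h\circ f^{mw}\big)+o(1)=O\big(e^{(2a_*+3-\eta m)w}\big)+o(1)=o(1).
$$
So the functions $g_j$ are asymptotically orthogonal. On the other hand, \eqref{eq:gj} with $F'=F$ shows that $\int F(x_{-K},\dots,x_0)\,g_j(x_0)\,d\mu=\mathcal I+o(1)$ for every $j$. Averaging over $j$ and using the Cauchy--Schwarz inequality, we get
$$
|\mathcal I|\le\Big\|\frac1R\sum_{j=1}^Rg_j\Big\|_{L^2(\mu)}+o(1)\le R^{-1/2}+o(1).
$$
Since $R$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmA}}

Put
$$
\kappa:=\frac{\delta}{4m},\qquad w:=\Big\lfloor\frac{\delta n}{m}\Big\rfloor,\qquad K:=\Big\lceil\frac{2m}{\delta}\Big\rceil .
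$$
For large $n$ we have $Kw\ge n$ and $\kappa n\le w/2$. List the intervals in increasing order, and note that $\ell\le1+1/\delta$.

Move the origin of time to the right endpoint of $I_{\ell-1}$. Then $I_1,\dots,I_{\ell-1}\subset[-Kw,0]$ and $I_\ell\subset[mw,Kw]$. Each $f^kx$ is the image of $x_{\lfloor k/w\rfloor}$ under $f^j$ for some $0\le j<w$. Hence $\prod_{i<\ell}G_i[x]$ is a function of $(x_{-K},\dots,x_0)$, and $G_\ell[x]$ is a function of $(x_m,\dots,x_{m+K})$. For large $n$, both functions have Lipschitz constant at most $\ell e^{\kappa n}L^w\le e^{a_*w}$.

Proposition \ref{prop:two} therefore splits off the last factor, with an error $o(1)$ that is uniform in all the data. Repeating this $\ell-1$ times proves the theorem. \qed

\subsection{Step IV: rare events}

Theorem \ref{ThmA} reduces the Poisson law to a second moment estimate. We define $N_B$ for any Borel set $B$ of positive measure by the formula in the introduction.

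\begin{proposition}\label{prop:poisson}
Let $B$ run through a sequence of Borel sets with $0<p:=\mu(B)\to0$. Assume the following.
\begin{itemize}
\item[(P1)] There are a constant $b>0$ and functions $h=h_B$ with $1_B\le h\le1$, $\Lip(h)\le p^{-b}$ and $\mu(h)=(1+o(1))p$.
\item[(P2)] For every $C>0$, the set of $y\in B$ such that $f^ky\in B$ for some $1\le k\le C\log(1/p)$ has measure $o(p)$.
\end{itemize}
Then $N_B$ converges in distribution to the Poisson process of intensity one.
\end{proposition}

\begin{proof}
Let $J\subset[0,\infty)$ be an interval of length $t<\infty$. By invariance, $\int N_B(J)\,d\mu\to t$. We first show that
\begin{equation}\label{eq:hit}
t-t^2-o(1)\le\mu\{N_B(J)\ge1\}\le t+o(1).
\end{equation}
The upper bound is Markov's inequality. For the lower bound, put $C:=(2b+3)/\eta$. By \eqref{EM} and (P1), for $k\ge C\log(1/p)$ we have
$$
\mu(B\cap f^{-k}B)\le\mu(h\cdot h\circ f^k)\le\mu(h)^2+O(p^3)=(1+o(1))p^2 .
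$$
Together with (P2), this shows that the points of $B$ which do not return to $B$ within time $t/p$ have measure at least $(1-t-o(1))p$. We now decompose the event $\{N_B(J)\ge1\}$ according to the time of the last visit in $J$. There are $t/p+O(1)$ possible times, and \eqref{eq:hit} follows.

Next, let $J_1,\dots,J_\ell\subset[0,T]$ be fixed intervals with disjoint closures. Put
$$
n:=\lceil T/p\rceil,\qquad I_i:=\{k\ge1:\ kp\in J_i\},\qquad G_i\big((y_k)_{k\in I_i}\big):=\prod_{k\in I_i}(1-h(y_k)).
$$
In $L^1(\mu)$, the function $G_i[\,\cdot\,]$ is within $n\,\mu(h-1_B)=o(1)$ of the indicator of $\{N_B(J_i)=0\}$. The Lipschitz constant of $G_i$ is at most $np^{-b}$, which is polynomial in $n$. The $I_i$ are at mutual distance at least $\delta n$ for some fixed $\delta>0$. Hence Theorem \ref{ThmA} gives
\begin{equation}\label{eq:void}
\mu\{N_B(J_1\cup\dots\cup J_\ell)=0\}=\prod_{i=1}^\ell\mu\{N_B(J_i)=0\}+o(1).
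\end{equation}

Finally, let $U$ be a finite union of bounded intervals, and let $t>0$ be small. Choose intervals $J_i\subset U$ with disjoint closures, of lengths at most $t$, and of total length at least $|U|-t$. The rest of $U$ contains a visit with probability at most $t+o(1)$. By \eqref{eq:hit} and \eqref{eq:void},
$$
\mu\{N_B(U)=0\}=\prod_i\big(1-|J_i|+O(|J_i|^2)\big)+O(t)+o(1)=e^{-|U|}+O_U(t)+o(1).
$$
Thus $\mu\{N_B(U)=0\}\to e^{-|U|}$. By Kallenberg's criterion \cite[Proposition 3.22]{Res}, convergence of these void probabilities and of the expectations $\int N_B(J)\,d\mu$ implies convergence to the Poisson process.
\end{proof}

\subsection{Proof of Theorem \ref{th:srb}}

We check (P1) and (P2) for balls by means of two lemmas, which are proved in Section \ref{sec:balls}.

\begin{lemma}\label{lem:balls}
For almost every $x$, we have $r^{d+1}\le\mu(B(x,r))\le r^{1/2}$ for all small $r$, and there is $b>1$ such that
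$$
\mu(B(x,r+r^b))=(1+o(1))\,\mu(B(x,r))\quad\text{as }r\to0 .
$$
\end{lemma}

\begin{lemma}\label{lem:rec}
For every $c>0$ and almost every $y$, we have $\inf_{k\ge1}e^{ck}\dist(f^ky,y)>0$.
\end{lemma}

Let $x$ and $b$ be as in Lemma \ref{lem:balls}, and put $B=B(x,r)$ and $p=\mu(B)$. The function
$$
h(y):=\max\big(0,\,1-r^{-b}\dist(y,B)\big)
$$
lies between the indicators of $B$ and $B(x,r+r^b)$, and $\Lip(h)\le r^{-b}\le p^{-2b}$. This gives (P1).

For (P2), fix $C\in\mathbb N$ and put $c:=1/(2C(d+1))$. By Lemma \ref{lem:rec}, the sets
$$
Y_j:=\big\{y:\ \dist(f^ky,y)\ge e^{-ck}/j\ \text{ for all }k\ge1\big\},\qquad j\ge1,
$$
cover almost all of $M$. So almost every $x$ is a density point of some $Y_j$. Let $y\in B\cap Y_j$ and $1\le k\le C\log(1/p)$. For small $r$ we have $k\le C(d+1)\log(1/r)$, and therefore
$$
\dist(f^ky,y)\ge r^{1/2}/j>2r .
$$
Hence $f^ky\notin B$. Since $\mu(B\setminus Y_j)=o(p)$, condition (P2) holds for this $C$.

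Discarding countably many null sets, we obtain (P1) and (P2) at almost every $x$, along every sequence $r\to0$. The theorem now follows from Proposition \ref{prop:poisson}. \qed

\section{Proof of Lemma \ref{lem:step}}\label{sec:step}

Denote the integrand by $\Theta_w$, so that $|\Theta_w|\le2$. Put $\rho:=e^{-(a+\eps)w}$. This is the scale on which we average. It satisfies
\begin{equation}\label{eq:scales}
\rho\,e^{aw}\to0,\qquad|v_w|/\rho\to0,\qquad L^w\rho^\alpha\to0 ,
\end{equation}
where the last property uses $a\ge a_*$.

\subsection{Reduction to small discs}

By \eqref{U3} and dominated convergence, it is enough to show that
$$
\int_V\Theta_w(\gamma(t))\,p(t)\,dt\to0
$$
for each $\Lambda$ and almost every $\omega$, where $\gamma=\gamma_\omega$ and $p=p_\omega$. Extend $p$ and $\Theta_w\circ\gamma$ by zero outside $V$. Partition $\bR^u$ into cubes of side $\rho$, and let $Q_w(t)$ be the cube containing $t$. The function $p_w(t):=\avg_{Q_w(t)}p$ converges to $p$ in $L^1$, and
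$$
\int\Theta_w(\gamma(t))\,p(t)\,dt=\int\Big(\avg_{Q_w(t)}\Theta_w\circ\gamma\Big)p(t)\,dt+O\big(\|p-p_w\|_{L^1}\big).
$$
By dominated convergence again, it suffices to prove that
\begin{equation}\label{eq:goal}
\avg_{Q_w(t)}\Theta_w\circ\gamma\longrightarrow0
\end{equation}
for every $t\in V$ such that $x:=\gamma(t)$ satisfies \eqref{eq:cs} and $D\gamma(t)\bR^u=E^u(x)$.

Fix such a $t$. We may assume that $x$ lies in the support of $\chi_i$, since otherwise the average vanishes for large $w$. We work in the $i$-th chart, write $Q=Q_w(t)$ and $v=v_w$, and allow the implied constants to depend on $x$.

\subsection{Freezing the past}

Put $\psi(z):=\Phi_w(\underline x,f^wz)$, where $\underline x$ is formed from the fixed point $x$. For $s\in Q$, by \eqref{U2}, the whole backward orbit of $\gamma(s)$ stays within $O(\rho)$ of that of $x$. By the first relation in \eqref{eq:scales},
\begin{equation}\label{eq:freeze}
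\Theta_w(\gamma(s))=\chi_i(x)\big(\psi(\gamma(s))-\psi(\gamma(s)+v)\big)+o(1),
\end{equation}
uniformly in $s\in Q$.

\subsection{The unstable part of the perturbation}

Let $\pi$ be the projection onto $E^u(x)$ along $E^{cs}(x)$. The map $\Psi:=\pi\circ\gamma$ is a $C^1$ diffeomorphism on a fixed neighbourhood of $t$. For large $w$, define
$$
\tau(s):=\Psi^{-1}\big(\Psi(s)+\pi v\big),\qquad s\in Q .
$$
The map $\tau$ is injective. Uniformly on $Q$, it satisfies
$$
|\tau(s)-s|\ll|v|=o(\rho)\quad\text{and}\quad D\tau(s)=D\Psi(\tau(s))^{-1}D\Psi(s)\to\mathrm{Id}.
$$
So $\tau(Q)$ has volume $(1+o(1))\rho^u$ and lies in the $o(\rho)$-neighbourhood of $Q$. Its symmetric difference with $Q$ therefore has volume $o(\rho^u)$. Since $|\psi|\le1$, a change of variables gives
\begin{equation}\label{eq:u}
\avg_{s\in Q}\psi(\gamma(\tau(s)))=\avg_{s\in Q}\psi(\gamma(s))+o(1).
\end{equation}

\subsection{The centre-stable part of the perturbation}

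Let $z:=\gamma(s)+v$ and $z':=\gamma(\tau(s))$. By the definition of $\tau$, the vector $z-z'$ lies \emph{exactly} in $E^{cs}(x)$, and $|z-z'|\ll|v|$. The segment $[z,z']$ stays within $O(\rho)$ of $x$. By \eqref{eq:lin} and \eqref{eq:scales}, $Df^w=Df^w(x)+o(1)$ on this segment. Using \eqref{eq:cs}, we obtain for large $w$
$$
\dist(f^wz,f^wz')\ll\big(\|Df^w|_{E^{cs}(x)}\|+1\big)|v|\ll e^{\eps w}|v|\le e^{-(a+\eps)w}.
$$
Hence
\begin{equation}\label{eq:c}
\psi(\gamma(s)+v)-\psi(\gamma(\tau(s)))=O(e^{-\eps w})
\end{equation}
uniformly in $s\in Q$. Combining \eqref{eq:freeze}, \eqref{eq:u} and \eqref{eq:c} gives \eqref{eq:goal}. \qed

\section{Proof of Lemmas \ref{lem:balls} and \ref{lem:rec}}\label{sec:balls}

Statements of both kinds are familiar in this subject; compare \cite{CC} for annuli and \cite{Sau} for recurrence. We give proofs that need only our assumptions.

\begin{proof}[Proof of Lemma \ref{lem:balls}]
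Cover $M$ by $O(2^{jd})$ balls of radius $2^{-j-1}$. This shows that the set of $x$ with $\mu(B(x,2^{-j}))<2^{-j(d+1/2)}$ has measure $O(2^{-j/2})$. The lower bound follows from the Borel--Cantelli lemma.

Let $\Lambda$ be as in Section \ref{sec:pesin}, and put $\nu:=\mu|_\Lambda$. By \eqref{U3}, $\nu(B(x,r))\ll r^u$. Since $u\ge1$, the upper bound holds at every density point of $\Lambda$.

We turn to the annuli. Slicing the graphs along the first coordinate of $V$, we obtain
$$
\nu\le C_\Lambda\int(c_\lambda)_*(ds)\,dP'(\lambda).
$$
Here $P'$ is a finite measure, and the $c_\lambda$ are curves on a bounded interval with uniformly bounded $C^{1+\beta}$ norms. By \eqref{U1}, after subdividing $V$ and $\Omega$ (and hence $\Lambda$) into finitely many pieces, we may assume that all the curves lie in a small ball and that all their velocities are close to one nonzero vector.

The function $D(x,y):=\dist(x,y)^2$ is smooth near the diagonal. On the diagonal, its mixed Hessian is $-2$ times the metric. Therefore
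\begin{equation}\label{eq:mixed}
\big|\partial_s\partial_tD(c_\lambda(s),c_{\lambda'}(t))\big|\gg1
\end{equation}
for all $\lambda,\lambda',s,t$. For $x\in\Lambda$ and $0<\theta<1$, put
$$
E_\theta(x):=\int\Leb\big\{t:\ |\partial_tD(x,c_{\lambda'}(t))|<\theta\big\}\,dP'(\lambda').
$$
By \eqref{eq:mixed} and Fubini's theorem, $\int E_\theta\,d\nu\ll\theta$. Markov's inequality and the Borel--Cantelli lemma along dyadic values of $\theta$ give $E_\theta(x)\ll_x\theta^{1/2}$ for $\nu$-almost every $x$.

Fix such an $x$ and an interval $J\subset\bR$ with $|J|<1$. The function $H(t):=D(x,c_{\lambda'}(t))$ has a $\beta$-H\"older derivative, uniformly in $\lambda'$. Cut its domain into $O(\theta^{-1/\beta})$ intervals on each of which $H'$ varies by at most $\theta/2$. If such an interval meets $\{|H'|\ge\theta\}$, then $|H'|\ge\theta/2$ throughout it, so it contains a set of measure at most $2|J|/\theta$ on which $H\in J$. Integrating over $\lambda'$ and taking $\theta=|J|^{\beta/(2+2\beta)}$, we get
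$$
\nu\{y:\ D(x,y)\in J\}\ll E_\theta(x)+|J|\,\theta^{-1-1/\beta}\ll_x|J|^{\beta/(4+4\beta)} .
$$
Let $B=B(x,r)$, $B^+=B(x,r+r^b)$ and $J=[r^2,(r+r^b)^2]$. If $b$ is large enough, then $\nu(B^+\setminus B)\ll_xr^{d+2}=o(\mu(B))$ for almost every $x\in\Lambda$. If $x$ is also a density point of $\Lambda$, then $\mu(B^+\setminus\Lambda)=o(\mu(B^+))$. Hence $\mu(B^+\setminus B)=o(\mu(B^+))$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rec}]
We may assume that $c<\eta/(d+3)$. For large $k$, put $\rho:=e^{-ck}$ and
$$
Z_k:=\big\{y:\ \dist(f^ky,y)<\rho,\ \ \mu(B(y,4\rho))\le2\rho^{1/2}\big\}.
$$
Cover $M$ by $O(\rho^{-d})$ balls $B_i$ of radius $\rho$ such that the balls $3B_i$ have bounded overlap. Choose $\phi_i$ with $1_{2B_i}\le\phi_i\le1_{3B_i}$ and $\Lip(\phi_i)\le\rho^{-1}$. If $y\in Z_k\cap B_i$, then $f^ky\in2B_i$ and $\mu(3B_i)\le2\rho^{1/2}$. Summing over the balls that meet $Z_k$ and using \eqref{EM}, we find that
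$$
\mu(Z_k)\le\sum_i\mu(\phi_i\cdot\phi_i\circ f^k)\ll\rho^{1/2}\sum_i\mu(3B_i)+e^{-\eta k}\rho^{-d-2}\ll e^{-ck/2}.
$$
By the Borel--Cantelli lemma and the upper bound in Lemma \ref{lem:balls}, almost every $y$ satisfies $\dist(f^ky,y)\ge e^{-ck}$ for all large $k$. Such a point is not periodic, so the remaining finitely many distances are positive.
\end{proof}

\section{Birkhoff sums}

We finish with the proof of Theorem \ref{th:clt}. Given Theorem \ref{ThmA}, this is the classical blocking argument for strongly mixing sequences; compare Denker \cite{Den}.

\begin{proof}[Proof of Theorem \ref{th:clt}]
By \eqref{EM}, $\mu(S_n^2)=\sigma^2n+O(1)$. Fix $\xi\in\bR$ and an integer $\ell\ge1$, and put $n':=\lfloor n/\ell\rfloor$. Split $S_n$ into $\ell$ consecutive blocks of length $n'$ and fewer than $\ell$ further terms. For small $\delta>0$, remove the first $\lceil\delta n\rceil$ terms of each block. This changes $S_n/\sqrt n$ by $O(\ell\sqrt\delta)+o(1)$ in $L^2(\mu)$.

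The exponential of $i\xi/\sqrt n$ times a shortened block is a function of the corresponding orbit segment with Lipschitz constant $O(\sqrt n)$. We apply Theorem \ref{ThmA} to these functions, restore the removed terms, and let $\delta\to0$. This gives
\begin{equation}\label{eq:div}
\mu\big(e^{i\xi S_n/\sqrt n}\big)-\mu\big(e^{i\xi S_{n'}/\sqrt n}\big)^\ell\longrightarrow0\quad\text{as }n\to\infty .
\end{equation}
The laws of $S_{n'}/\sqrt n$ are tight. So every limit point of the laws of $S_n/\sqrt n$ is an $\ell$-fold convolution power for every $\ell$, that is, it is infinitely divisible.

Suppose that $S_n^2/n$ is uniformly integrable, and write $Z:=S_{n'}/\sqrt{n'}$. Taylor's formula gives
$$
\mu\big(e^{i\xi S_{n'}/\sqrt n}\big)=1-\frac{\xi^2\sigma^2}{2\ell}+O_\xi\Big(\frac1\ell\,\mu\big(Z^2\min(1,|Z|/\sqrt\ell)\big)\Big)+o(1).
$$
The last expectation tends to zero as $\ell\to\infty$, uniformly in $n'$. Letting first $n\to\infty$ and then $\ell\to\infty$ in \eqref{eq:div}, we conclude that $\mu(e^{i\xi S_n/\sqrt n})\to e^{-\xi^2\sigma^2/2}$.

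Conversely, suppose that the laws converge to $\mathcal N(0,\sigma^2)$. Then $S_n^2/n$ converges in law and its mean converges to the mean of the limit, so it is uniformly integrable.
\end{proof}

\end{document}
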